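\documentclass{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\ida}{{\mathfrak a}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notationassumption}[theorem]{Notation and Assumptions}
\numberwithin{equation}{section}

\begin{document}

\title{Undecidability of the Existence of Morphisms and Sections for Smooth Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether there is a non-constant morphism from one smooth projective variety to another. The source may be taken to be a fixed threefold or, using the recent negative solution of Hilbert's Tenth Problem over $\Q$, a fixed abelian surface. We also show that for \emph{every} smooth projective variety $B$ of dimension at least two over the algebraic numbers, no algorithm decides whether a morphism from a smooth projective variety to $B$ has a section. Over a suitable abelian surface the last problem remains undecidable for smooth projective morphisms.
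\end{abstract}

\maketitle

\section{\bf Introduction}

The tenth of Hilbert's problems called for a procedure telling which polynomial equations can be solved in integers. Davis, Putnam, Robinson and Matiyasevich proved that there is no such procedure (see \cite{DPR} and \cite{Mat}). An integer solution is the same thing as a section of a scheme over $\operatorname{Spec}\Z$, so the problem has a geometric counterpart, in which $\operatorname{Spec}\Z$ is replaced by an algebraic variety. Our subject is the case where all the varieties involved are smooth and projective.

Throughout, $k$ is the field of algebraic numbers in $\C$, and a variety is an integral separated $k$-scheme of finite type. Varieties and morphisms are handed to an algorithm by their equations.

\begin{definition}
Let $B$ and $X$ be smooth projective varieties. The \emph{section problem over $B$} asks, given a smooth projective variety $Y$ and a surjective morphism $f:Y\to B$, whether there is a morphism $\sigma:B\to Y$ with $f\circ\sigma=\mathrm{id}_B$. The \emph{morphism problem with source $X$} asks, given a smooth projective variety $Y$, whether there is a non-constant morphism $X\to Y$.
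\end{definition}

The answers do not change if we allow morphisms over $\C$, since such a morphism can be spread out over a variety and then specialized to a $k$-point. Thus both problems are also questions about holomorphic maps of compact complex manifolds.

Several neighboring problems are known to be undecidable. Denef's theorem on polynomial rings in \cite{Den} says that one cannot decide whether an \emph{affine} scheme over $\Aff^1$ has a section. Using Pell equations in a similar way, Kanel-Belov and Chilikov showed in \cite{KBC} that one cannot decide whether one affine variety embeds in another (see also \cite{Kol}). Kim and Roush proved in \cite{KR} that the existence of a \emph{rational} section over $\PP^2$ is undecidable, and Eisentr\"ager extended this in \cite{Eis} to every base of dimension at least two. For smooth projective varieties, Poonen showed in \cite{Po1} that one cannot decide whether some automorphism carries a \emph{marked point} into a \emph{marked subvariety}. A survey of the area is in \cite{Po2}.

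These theorems do not apply to the two problems above, which to our knowledge have been open. The difficulty is that projectivity creates solutions. If one compactifies a variety encoding a Diophantine equation, one expects new sections which meet the boundary or lie inside it, and there is no marked point or subvariety with which to rule them out. In the other direction, a rational section over a base of dimension at least two need not be regular.

We turn the last fact to our advantage. A morphism from a surface lifts to a blow-up only if the ideal of the center becomes locally principal on the surface, and so blowing up inside the boundary can remove unwanted sections. This leads to the following results.

\subsection*{Theorem}
Let $B$ be any smooth projective variety of dimension at least two. Then the section problem over $B$ is undecidable. (See Theorem \ref{thm:section}.)

\subsection*{Theorem}
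Let $A$ be an abelian variety of dimension at least two with $\operatorname{End}(A)=\Z$. Then the section problem over $A$ is undecidable even when $f$ is required to be a smooth morphism. (See Theorem \ref{thm:smooth}.)

\subsection*{Theorem}
In every dimension $g\geq 3$ there is a smooth projective variety $X$ of general type for which the morphism problem with source $X$ is undecidable. The morphism problem is also undecidable when the source is an abelian variety as in the preceding theorem. (See Theorem \ref{thm:morphism}.)

\medskip

The assertion about an abelian source implies that no algorithm decides whether a smooth projective variety contains a simple abelian surface. That assertion and this consequence use the undecidability of Hilbert's Tenth Problem over $\Q$, announced in \cite{OAI}, in the form given by Bhargava and Burungale in the recent preprint \cite{BB}. Everything else uses only the classical theorem over $\Z$. We do not settle the case of curves. When $B$ is a curve every rational section is regular, so the section problem is a case of Hilbert's Tenth Problem over $k(B)$, which is open.

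As in \cite{Den}, \cite{KR} and \cite{Po1}, integers are represented by multiplication maps on abelian varieties. In \cite{Den} and \cite{Po1} such an integer is read off from a derivative at a point. We read it off from a class in $H^1(\calO)$, by means of the additive torsor over an elliptic curve which occurs in a well-known example of Serre (see \cite[Chapter VI]{Har}). Our second construction expresses quadratic equations by the vanishing of cohomology classes. An encoding of this kind is used for continuous maps in \cite{CKMVW}.

\section{\bf Preliminary Results.}

This section collects the undecidable problems from which we start and some standard geometric facts.

\begin{theorem}\label{thm:htp}
\begin{enumerate}
\item No algorithm decides whether a polynomial with integer coefficients has a zero in integers. (See \cite{DPR} and \cite{Mat}.)
\item No algorithm decides whether a projective variety over $\Q$ has a rational point. (See \cite[Corollary 1.2]{BB}.)
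\end{enumerate}
\end{theorem}

We need both statements in terms of quadratic forms. In the first one, a norm equation serves to remove the solutions at infinity.

\begin{proposition}\label{prop:quadZ}
From a polynomial $F$ with integer coefficients one can compute $r\geq1$ and quadratic forms $Q_1,\ldots,Q_s\in\Z[n_0,\ldots,n_r]$ with the following properties.
\begin{enumerate}
\item $F$ has an integer zero if and only if the $Q_j$ have a common integer zero with $n_0=1$.
\item The only common integer zero of the $Q_j$ with $n_0=0$ is the zero vector.
\end{enumerate}
\end{proposition}

\begin{proof}
Following Skolem, introduce a new unknown for each subexpression of $F$. This replaces $F=0$ by a system of equations of degree at most two in unknowns $y_1,\ldots,y_l$. Use $n_0$ to make each equation homogeneous of degree two. Then add six unknowns and the two equations
\[
u^2-2v^2=n_0^2,\qquad y_1^2+\cdots+y_l^2+w_1^2+\cdots+w_4^2=u^2.
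\]
If $n_0=1$, the first equation has solutions with $u$ arbitrarily large. By the four squares theorem the new equations then put no restriction on the $y_i$. If $n_0=0$, the first equation gives $u=v=0$, and the second forces all the other unknowns to vanish.
\end{proof}

\begin{proposition}\label{prop:quadQ}
No algorithm decides whether finitely many quadratic forms with integer coefficients have a common non-zero integer zero.
\end{proposition}

\begin{proof}
A projective variety over $\Q$ can be defined by forms of a single degree $d$. Under the $d$-th Veronese embedding these become linear forms, while the image of the embedding is cut out by explicit quadrics. Square the linear forms, clear denominators, and apply Theorem \ref{thm:htp}(2).
\end{proof}

We use without comment the effectivity of the usual operations with quasi-projective schemes, such as forming fiber products, blow-ups, singular loci and irreducible components. We also need effective resolution of singularities.

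\begin{proposition}\label{prop:resolution}
\begin{enumerate}
\item Given a smooth quasi-projective variety $U$ and a morphism from $U$ to a projective variety $B$, one can compute a smooth projective variety $Y_0$ containing $U$ as the complement of an effective divisor, such that the morphism extends to $Y_0$.
\item Given non-zero ideal sheaves $\ida_0,\ldots,\ida_m$ on a smooth projective variety $Y_0$, one can compute a smooth projective variety $Y$ and a birational morphism $Y\to Y_0$, which is an isomorphism away from the zero sets of the $\ida_j$, such that every $\ida_j\calO_Y$ is invertible.
\end{enumerate}
(See \cite{Hir} and \cite{BM}. For the second part, principalize the product of the ideals.)
\end{proposition}

The next lemma is the source of all our obstructions.

\begin{lemma}\label{le:lift}
Let $Y\to Y_0$ be a morphism of varieties, and let $\ida$ be an ideal sheaf on $Y_0$, with zero set $Z$, such that $\ida\calO_Y$ is invertible. Let $S$ be a variety and let $\varphi:S\to Y_0$ be a morphism which lifts to $Y$. Then $\ida\calO_S$ is locally principal. In particular, $\varphi^{-1}(Z)$ is not a non-empty set of codimension at least two.
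\end{lemma}

\begin{proof}
The pullback of a local generator of $\ida\calO_Y$ generates $\ida\calO_S$. The last assertion follows from Krull's principal ideal theorem.
\end{proof}

\begin{lemma}\label{le:hodge}
Let $S$ be a smooth projective surface and let $P$ be an effective divisor on $S$ with $P^2>0$.
\begin{enumerate}
\item Distinct irreducible curves disjoint from $P$ have linearly independent numerical classes.
\item If $\Gamma$ is an effective divisor disjoint from $P$, then every regular function on $S\setminus\Gamma$ is constant.
\item A morphism from $S$ to a smooth projective curve which is constant on each component of $P$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Hodge index theorem, an effective divisor $G$ with $G\cdot P=0$ and $G^2\geq0$ is numerically trivial, and therefore zero.

In (1), a linear relation can be written as $G\equiv G'$, with $G$ and $G'$ effective and without common components. Then $G^2=G\cdot G'\geq0$, so $G=0$, and likewise $G'=0$. In (2), let $G$ be the divisor of poles of a non-zero regular function on $S\setminus\Gamma$. It is linearly equivalent to the divisor of zeros, so $G^2\geq0$ and $G=0$. In (3), if the morphism were non-constant, the pullback $G$ of a point would be a non-zero effective divisor with $G^2=G\cdot P=0$.
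\end{proof}

\begin{lemma}\label{le:picard}
Let $X$ be a smooth projective variety of dimension at least two and Picard number one. Then any two non-zero effective divisors on $X$ meet, and every non-constant morphism from $X$ to a projective scheme is finite.
\end{lemma}

\begin{proof}
Every non-zero effective divisor on $X$ is ample, which gives the first assertion. The pullback of an ample class under a non-constant morphism is nef and numerically non-zero. Hence it is ample, and no curve is contracted.
\end{proof}

\section{\bf Rational Numbers and Additive Torsors.}

Here we construct quasi-projective schemes over an arbitrary base whose sections detect integers.

\begin{notationassumption}\label{not:base}
The following data are fixed until the end of Section \ref{sec:section}. They depend only on $B$, so our algorithms may treat them as constants.
\begin{itemize}
\item Let $B$ be a smooth projective variety of dimension $b\geq2$.
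\item Let $S\subseteq B$ be a smooth irreducible closed surface, let $\rho$ be its Picard number, and let $x\in S(k)$.
\item Let $E$ be an elliptic curve with $\operatorname{End}(E)=\Z$, and let $\eta$ be a non-zero element of $H^1(E,\calO_E)$.
\item Choose finite surjective morphisms $B\to\PP^b$ and $E^b\to\PP^b$, and let $B'=B\times_{\PP^b}E^b$. A finite surjective morphism of smooth varieties is flat, so $B'\to B$ is finite, flat and surjective.
\item Let $S'$ be a smooth projective resolution of a reduced irreducible component of $S\times_BB'$. Then $S'\to S$ is surjective and generically finite, and the image of $S'$ in $E^b$ is a surface.
\item Let $\iota:B'\to E$ be a coordinate projection which is non-constant on $S'$. We also write $\iota$ for its composite with any morphism to $B'$.
\item The group $\Lambda$ of morphisms $S'\to E$ modulo constants is $\operatorname{Hom}(\operatorname{Alb}S',E)$, a free abelian group of finite rank. Let $N$ be the positive integer such that $\{\lambda\in\Q:\lambda\iota\in\Lambda\}=\frac1N\Z$.
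\end{itemize}
\end{notationassumption}

\begin{lemma}\label{le:eta}
\begin{enumerate}
\item For any $k$-scheme $Z$ and morphisms $\alpha,\beta:Z\to E$ we have $(\alpha+\beta)^*\eta=\alpha^*\eta+\beta^*\eta$ in $H^1(Z,\calO_Z)$.
\item Let $C$ be a smooth projective curve and let $\alpha,\beta:C\to E$ be morphisms. Then $\alpha^*\eta=0$ if and only if $\alpha$ is constant. If $\beta$ is non-constant and $\alpha^*\eta=\lambda\beta^*\eta$ with $\lambda\in k$, then $\lambda\in\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the K\"unneth formula, a class in $H^1(E\times E,\calO)$ is determined by its restrictions to the two axes. Hence the pullback of $\eta$ under addition is the sum of its pullbacks under the two projections, and (1) follows.

For (2) extend scalars to $\C$. Under the Hodge decomposition, $\eta$ is the complex conjugate of a non-zero holomorphic differential $\omega$, and $\alpha^*\omega=0$ exactly when $\alpha$ is constant. The relation $\alpha^*\eta=\lambda\beta^*\eta$ gives $\alpha^*\omega=\bar\lambda\beta^*\omega$. The periods of $\beta^*\omega$ form a subgroup of finite index in the period lattice of $\omega$, and multiplication by $\bar\lambda$ maps this subgroup into the lattice. Therefore $\bar\lambda\in\operatorname{End}(E)\otimes\Q=\Q$.
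\end{proof}

\begin{proposition}\label{prop:U}
Given a smooth locally closed subvariety $V\subseteq\Aff^r$, one can compute a quasi-projective scheme $U_V$ and a smooth morphism $U_V\to B\times V$ with the following property. Let $Z$ be a $B$-scheme and let $\lambda=(\lambda_1,\ldots,\lambda_r)\in V(k)$. Then $Z\to B\times\{\lambda\}$ lifts to $U_V$ if and only if there are morphisms $\alpha_1,\ldots,\alpha_r:Z\times_BB'\to E$ such that
\begin{equation}\label{eq:eta}
\alpha_i^*\eta=\lambda_i\,\iota^*\eta\quad\mbox{in }H^1(Z\times_BB',\calO),\qquad i=1,\ldots,r.
\end{equation}
\end{proposition}

\begin{proof}
A class in $H^1(\calO)$ of a scheme defines a $\G_a$-torsor, which is smooth and affine over the scheme. A morphism to the scheme lifts to the torsor exactly when the pullback of the class is zero. On $B'\times V\times E^r$, let $t_i$ be the $i$-th coordinate function of $V$ and let $\varepsilon_i$ be the $i$-th projection to $E$. Let $T$ be the fiber product of the $r$ torsors with classes
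\[
\varepsilon_i^*\eta-t_i\,\iota^*\eta .
\]
It can be written down from a \v{C}ech cocycle for $\eta$. It is quasi-projective, and it is smooth over $B'\times V$.

Let $U_V$ be the Weil restriction of $T$ along the finite flat morphism $B'\times V\to B\times V$. By \cite[Section 7.6, Theorem 4 and Proposition 5]{BLR}, the Weil restriction of a smooth quasi-projective scheme along a finite locally free morphism exists and is smooth. Concretely, $U_V$ is the open subscheme of the relative Hilbert scheme of points of $T$ over $B\times V$ which parametrizes the subschemes projecting isomorphically onto fibers of $B'\times V$. Hence it is quasi-projective and can be computed. By the definition of Weil restriction, a lift of $Z\to B\times\{\lambda\}$ to $U_V$ is a lift of $Z\times_BB'\to B'\times\{\lambda\}$ to $T$. Such a lift exists exactly when there are $\alpha_i$ satisfying (\ref{eq:eta}).
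\end{proof}

\section{\bf Sections and the Boundary of a Compactification.}

We would like to compactify $U_V$ so that no section meets the boundary. For an arbitrary base we prove a weaker statement, which is sufficient.

\begin{proposition}\label{prop:boundary}
Given a smooth quasi-projective variety $U$ with a dominant morphism to $B$, one can compute a smooth projective variety $Y$ containing $U$ as an open subset, and an extension $f:Y\to B$ of the morphism, with the following property. For every section $\sigma$ of $f$ there are disjoint effective divisors $\Gamma$ and $P$ on $S$ such that
\[
\sigma(S\setminus\Gamma)\subseteq U\qquad\mbox{and}\qquad P^2>0.
\]
\end{proposition}

\begin{proof}
Let $f_0:Y_0\to B$ be a compactification as in Proposition \ref{prop:resolution}(1), with boundary divisor $D$, and let $e=\dim Y_0$. Choose a very ample divisor $H$ on $Y_0$ such that $H-D$ is very ample too. Put $m=e(\rho+1)+1$, and choose $H_1,\ldots,H_m\in|H|$ so that any $e+1$ of them have empty intersection. These choices can be made by a search. Let ${\mathfrak m}_x\subset\calO_B$ be the ideal of $x$, and set
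\[
\ida_0=\calO(-D)+{\mathfrak m}_x\calO_{Y_0},\qquad \ida_j=\calO(-D)+\calO(-H_j),\quad j=1,\ldots,m.
\]
The zero sets of these ideals lie in $D$. Let $Y\to Y_0$ be given by Proposition \ref{prop:resolution}(2). It is an isomorphism over $U$.

Let $\sigma$ be a section of $f$, and let $\varphi:S\to Y_0$ be the morphism it induces. Since $f_0\circ\varphi$ is the inclusion of $S$ in $B$, the morphism $\varphi$ is a closed immersion. If $\varphi(S)$ were contained in $D$, the zero set of $\ida_0\calO_S$ would be $\{x\}$, contrary to Lemma \ref{le:lift}. So $\Gamma=\varphi^*D$ is an effective divisor, and $\sigma(S\setminus\Gamma)\subseteq U$. If $\Gamma=0$, we can take for $P$ any ample effective divisor. Assume from now on that $\Gamma\neq0$.

Let $\Gamma_1,\ldots,\Gamma_l$ be distinct components of $\Gamma$, where $1\leq l\leq\rho+1$. Each $\varphi(\Gamma_i)$ is contained in at most $e$ of the $H_j$, so some $H_j$ contains none of them. Put $\Delta=\varphi^*H_j$, let $G$ be the largest effective divisor with $G\leq\Gamma$ and $G\leq\Delta$, and write
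\[
\Gamma=G+\Gamma',\qquad \Delta=G+P .
\]
Then $\Gamma'$ and $P$ have no common component, and every $\Gamma_i$ is a component of $\Gamma'$. By Lemma \ref{le:lift} the ideal
\[
\ida_j\calO_S=\calO(-G)\cdot\bigl(\calO(-\Gamma')+\calO(-P)\bigr)
\]
is locally principal, and hence so is its second factor. The zero set $\Gamma'\cap P$ of that factor is finite, and therefore empty. Further, $L=\Delta-\Gamma$ is ample, being the pullback of $H_j-D$ under a closed immersion, and $P=L+\Gamma'$. Consequently
\[
P^2=P\cdot L+P\cdot\Gamma'=P\cdot L=L^2+\Gamma'\cdot L>0 .
\]
Lemma \ref{le:hodge}(1) now shows that $l\leq\rho$. Thus $\Gamma$ has at most $\rho$ components, and we may run the argument with $\Gamma_1,\ldots,\Gamma_l$ equal to the list of all of them. The resulting divisor $P$ is disjoint from $\Gamma$.
\end{proof}

\section{\bf The Section Problem over an Arbitrary Base.}\label{sec:section}

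We now put the last two sections together.

\begin{proposition}\label{prop:sound}
Let $V\subseteq\Aff^r$ be a smooth locally closed subvariety. Let $Y_1,\ldots,Y_c$ be the varieties obtained by applying Proposition \ref{prop:boundary} to the connected components of $U_V$.
\begin{enumerate}
\item If $V$ has a point in $\Z^r$, then some $Y_a\to B$ has a section.
\item If some $Y_a\to B$ has a section, then $V$ has a point in $(\frac1N\Z)^r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $U_V$ is smooth over $B$, its connected components are smooth varieties dominating $B$. So the $Y_a$ are defined, and they map onto $B$.

Let $\lambda\in V(k)\cap\Z^r$. By Lemma \ref{le:eta}(1), the morphisms $\alpha_i=\lambda_i\iota$ satisfy (\ref{eq:eta}) with $Z=B$. We obtain a section $B\to U_V$, and it lies in one connected component. This proves (1).

For (2), let $\sigma$ be a section of $Y_a\to B$, and let $\Gamma$ and $P$ be as in Proposition \ref{prop:boundary}. By Lemma \ref{le:hodge}(2), the composite $S\setminus\Gamma\to U_V\to V$ is constant. Denote its value by $\lambda$, and apply Proposition \ref{prop:U} with $Z=S\setminus\Gamma$. After pulling back, we obtain morphisms $\alpha_i$ to $E$, defined on the preimage $S^\circ$ of $S\setminus\Gamma$ in $S'$, such that $\alpha_i^*\eta=\lambda_i\iota^*\eta$ on $S^\circ$. A rational map from a smooth variety to an abelian variety is a morphism, so each $\alpha_i$ extends to $S'$.

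Let $P'$ be the pullback of $P$ to $S'$. Then $(P')^2>0$ and $P'$ is supported in $S^\circ$. On the normalization of every component of $P'$ we therefore have
\[
\alpha_i^*\eta=\lambda_i\,\iota^*\eta .
\]
By Lemma \ref{le:hodge}(3), the morphism $\iota$ is non-constant on at least one of these components. So Lemma \ref{le:eta}(2) gives $\lambda_i=u/v$ with $u,v\in\Z$ and $v\neq0$. By both parts of Lemma \ref{le:eta}, the morphism $v\alpha_i-u\iota$ is constant on every component of $P'$. By Lemma \ref{le:hodge}(3) again, it is constant on $S'$. Thus $\lambda_i\iota=\alpha_i$ in $\Lambda\otimes\Q$, and $\lambda_i\in\frac1N\Z$.
\end{proof}

\begin{theorem}\label{thm:section}
For every smooth projective variety $B$ of dimension at least two, the section problem over $B$ is undecidable.
\end{theorem}

\begin{proof}
Given $F\in\Z[y_1,\ldots,y_l]$, let $V_F\subseteq\Aff^{2l}$ be the closed set defined by
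\[
F(y_1,\ldots,y_l)=0,\qquad z_i=y_i^N,\quad i=1,\ldots,l.
\]
Suppose a point of $V_F$ has all its coordinates in $\frac1N\Z$. If $d$ is the denominator of $y_i$, then $d^N$ divides $N$. Since $2^N>N$, we get $d=1$. So the point is integral and gives an integer zero of $F$. Conversely, every integer zero of $F$ gives an integral point of $V_F$.

By repeatedly taking irreducible components and singular loci, write $V_F$ as a finite union of smooth locally closed subvarieties. Apply Proposition \ref{prop:sound} to each of them. This produces, effectively in $F$, a finite list of instances of the section problem over $B$. At least one instance has a positive answer if and only if $F$ has an integer zero. The result now follows from Theorem \ref{thm:htp}(1).
\end{proof}

\section{\bf Modified Projective Line Bundles.}

The construction above gives no control over the fibers of $Y\to B$. They may be singular, and they may contain projective spaces large enough to receive non-constant morphisms from $B$. For the remaining theorems we use a different construction, in which every blow-up has a smooth center of codimension two.

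\begin{notationassumption}\label{not:R}
In this section we use the following notation.
\begin{itemize}
\item Let $W$ be a smooth projective variety and let $M$ be a line bundle on $W$.
\item Call a finite family of effective divisors on a smooth variety \emph{transversal} if at every point the local equations of the members passing through it have linearly independent differentials. Let $H,H'$ be a transversal pair on $W$.
\item Let $R_0=\PP(\calO_W\oplus M)$. Let $D_0$ and $D_\infty$ be the two disjoint sections given by the summands, and let $D=D_0\cup D_\infty$. Then $R_0\setminus D$ is the $\G_m$-torsor of $M$, and $\calO(D_0-D_\infty)$ is the pullback of $M^{\pm1}$.
\item Let $R_1$ be the blow-up of $R_0$ along the part of $D$ lying over $H$, and let $J\subset R_1$ be the exceptional divisor. Thus $J$ is a $\PP^1$-bundle over two disjoint copies of $H$.
\item Let $R=R(M,H,H')$ be the blow-up of $R_1$ along the part of $J$ lying over $H\cap H'$.
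\end{itemize}
Both centers are smooth of codimension two and lie over $D$. Hence $R\to R_0$ is an isomorphism over $R_0\setminus D$, and each morphism in the chain $R\to R_1\to R_0\to W$ has connected fibers of dimension at most one.
\end{notationassumption}

\begin{lemma}\label{le:R}
Let $X$ be a smooth projective variety of dimension at least two and Picard number one. Measure degrees of divisors on $X$ as rational multiples of a fixed ample class. Let $\varphi:X\to W$ be a morphism.
\begin{enumerate}
\item If $\varphi^*M$ is trivial, then $\varphi$ lifts to $R$.
\item Assume that $\Delta=\varphi^*H$ and $\Delta'=\varphi^*H'$ are non-zero effective divisors without common components, and that every irreducible component of $\Delta$ has degree greater than $|\deg\varphi^*M|$. If $\varphi$ lifts to $R$, then $\varphi^*M$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
A trivialization of $\varphi^*M$ is a lift of $\varphi$ to $R_0\setminus D$, which proves (1).

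For (2), let $\psi_0:X\to R_0$ and $\psi_1:X\to R_1$ be induced by a lift to $R$. Suppose first that $\psi_0(X)\subseteq D_0$. Since $\varphi(X)\not\subseteq H$, the image of $\psi_1$ lies in the strict transform of $D_0$. This strict transform maps isomorphically to $W$ and meets $J$ exactly over $H$. Hence the preimage in $X$ of the second center is $\Delta\cap\Delta'$. This set is non-empty by Lemma \ref{le:picard}, and it has codimension two, contrary to Lemma \ref{le:lift}. The same argument shows that $\psi_0(X)\not\subseteq D_\infty$.

It follows that $\psi_0^*D_0$ and $\psi_0^*D_\infty$ are disjoint effective divisors. By Lemma \ref{le:picard}, one of them is zero. Therefore $\Gamma=\psi_0^*D$ satisfies $\calO(\Gamma)\cong\varphi^*M^{\pm1}$, and $\deg\Gamma=|\deg\varphi^*M|$. By the assumption on degrees, $\Gamma$ and $\Delta$ have no common component. If $\Gamma\neq0$, the preimage $\Gamma\cap\Delta$ of the first center is non-empty of codimension two, again contrary to Lemma \ref{le:lift}. So $\Gamma=0$ and $\varphi^*M$ is trivial.
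\end{proof}

We will impose several such conditions at once by taking a fiber product.

\begin{lemma}\label{le:product}
Let $(M_a,H_a,H'_a)$ be finitely many triples such that all the divisors $H_a$ and $H'_a$ together form a transversal family. Let $Y$ be the fiber product over $W$ of the varieties $R(M_a,H_a,H_a')$.
\begin{enumerate}
\item $Y$ is a smooth projective variety.
\item If $W\to B$ is a smooth morphism to a smooth variety and the family restricts to a transversal family on every fiber, then $Y\to B$ is smooth.
\item Let $X$ be a projective variety with no non-constant morphism to a curve. If $X\to Y$ is non-constant, then so is the composite $X\to W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in W(k)$. On a neighborhood $W^\circ$ of $w$ we may assume that all the $M_a$ are trivial, that the divisors not passing through $w$ are absent, and that the others have equations $h_1,\ldots,h_l$. After shrinking $W^\circ$, the morphism $h=(h_1,\ldots,h_l):W^\circ\to\Aff^l$ is smooth. Blowing up commutes with flat base change. So over $W^\circ$ each factor of $Y$ is the pullback of a smooth variety over $\Aff^2$, over $\Aff^1$ or over a point, namely of the same construction applied to the trivial bundle and the coordinate divisors. Different factors use different coordinates $h_i$. Hence
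\[
Y\times_WW^\circ\cong W^\circ\times_{\Aff^l}Z
\]
for a smooth variety $Z$, which is a product of these models and an affine space. The right side is smooth over $Z$, so $Y$ is smooth. It is projective and surjective over $W$ with connected fibers, so it is connected. This proves (1).

Under the assumption in (2), the morphism $W^\circ\to B\times\Aff^l$ is smooth near $w$. Then $W^\circ\times_{\Aff^l}Z$ is smooth over $B\times Z$ there, and hence over $B$.

For (3), suppose that $X\to W$ is constant. Going up the chain $R\to R_1\to R_0\to W$ one step at a time, we find that $X$ maps into a fiber of dimension at most one, and hence to a point. This holds for every factor of $Y$.
\end{proof}

\section{\bf Non-constant Morphisms and Sections of Smooth Families.}

In this section the line bundles $M$ will encode quadratic forms.

\begin{notationassumption}\label{not:A}
We fix the following data.
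\begin{itemize}
\item Let $A$ be an abelian variety of dimension $g\geq2$ with $\operatorname{End}(A)=\Z$. Its Picard number is one. Such varieties exist for every $g$: by \cite{Zar}, one can take the Jacobian of $y^2=h(t)$, where $h\in\Q[t]$ has degree $2g+1$ and Galois group $S_{2g+1}$.
\item Let $\Theta$ be a symmetric ample line bundle on $A$, so that $[n]^*\Theta\cong\Theta^{n^2}$ for all $n\in\Z$ (see \cite[Section 6]{Mum}).
\item Let $\pi:X\to A$ be either the identity of $A$ or, if $g\geq3$, the double cover of Lemma \ref{le:cover}. In both cases $X$ has Picard number one, and every morphism $X\to A$ has the form $n\pi+a$ with $n\in\Z$ and $a\in A(k)$. Call $n$ the \emph{index} of the morphism. Normalize degrees on $X$ by $\deg\pi^*\Theta=1$.
\item Let $Q_j=\sum_{0\leq u\leq v\leq r}c_{juv}n_un_v$, for $j=1,\ldots,s$, be quadratic forms with integer coefficients, where $r\geq1$.
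\item Let $W=X\times A^r$. Let $p_0:W\to A$ be the first projection followed by $\pi$, and let $p_1,\ldots,p_r:W\to A$ be the other projections.
\item Define line bundles on $W$ by
\[
M_j=\bigotimes_{u\leq v}\bigl((p_u+p_v)^*\Theta\otimes p_u^*\Theta^{-1}\otimes p_v^*\Theta^{-1}\bigr)^{c_{juv}}.
\]
\item Let $m\geq3$ be an integer with $m>4\sum_{u\leq v}|c_{juv}|$ for every $j$.
\item Let $H_1,H_1',\ldots,H_s,H_s'\in|\Theta^m|$ be a transversal family on $A$ whose pullback to $X$ is transversal as well. Such a family exists by Bertini's theorem and can be found by a search.
\end{itemize}
\end{notationassumption}

\begin{lemma}\label{le:degrees}
\begin{enumerate}
\item Let $\varphi:X\to W$ be a morphism, and let $n_i$ be the index of $p_i\circ\varphi$. Then $\deg\varphi^*M_j=2Q_j(n_0,\ldots,n_r)$. If $p_i\circ\varphi=n_i\pi$ for all $i$ and $Q_j(n_0,\ldots,n_r)=0$, then $\varphi^*M_j$ is trivial.
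\item Let $\beta:X\to A$ have index $n\neq0$. Then $\beta^*H_j$ and $\beta^*H_j'$ are non-zero effective divisors without common components, and every irreducible component of $\beta^*H_j$ has degree at least $mn^2/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p_i\circ\varphi=n_i\pi$ for all $i$, the identity $(n_u+n_v)^2-n_u^2-n_v^2=2n_un_v$ gives $\varphi^*M_j\cong\pi^*\Theta^{2Q_j(n_0,\ldots,n_r)}$. Translations of $A$ preserve numerical classes, so in general the same formula holds up to numerical equivalence. This proves (1).

In (2), the morphism $\beta$ is finite and surjective and $H_j\cap H_j'$ has codimension two, which gives the first assertion. Write $\beta=\gamma\circ\pi$, where $\gamma:A\to A$ is multiplication by $n$ followed by a translation. Since $\gamma$ is \'etale, the divisor $\gamma^*H_j$ is smooth. It is ample and $g\geq2$, so it is connected, and hence irreducible. Any component $C$ of $\beta^*H_j$ therefore maps onto it under $\pi$. By the projection formula,
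\[
\deg C\cdot\deg\pi\cdot(\Theta^g)=C\cdot(\pi^*\Theta)^{g-1}\geq\gamma^*H_j\cdot\Theta^{g-1}=mn^2(\Theta^g),
\]
where the powers denote intersection products. Since $\deg\pi\leq2$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:morphism}
Let $Y$ be the fiber product over $W$ of the varieties $R(M_j,p_i^*H_j,p_i^*H_j')$, for $0\leq i\leq r$ and $1\leq j\leq s$. Then $Y$ is a smooth projective variety, and the following statements hold.
\begin{enumerate}
\item If $X=A$, there is a non-constant morphism $X\to Y$ if and only if the $Q_j$ have a common non-zero integer zero.
\item Suppose that $X$ is the double cover and that the $Q_j$ have no common non-zero integer zero with $n_0=0$. Then there is a non-constant morphism $X\to Y$ if and only if the $Q_j$ have a common integer zero with $n_0=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The divisors involved are pulled back from transversal families on the different factors of $W$. So they form a transversal family, and Lemma \ref{le:product} applies.

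Suppose $X\to Y$ is non-constant. By Lemmas \ref{le:picard} and \ref{le:product}(3), so is the composite $\varphi:X\to W$. Let $n_i$ be the index of $p_i\circ\varphi$. Since $\pi$ is finite, the vector $n=(n_0,\ldots,n_r)$ is not zero. Choose $i$ with $|n_i|$ maximal. By the choice of $m$,
\begin{equation}\label{eq:bound}
|\deg\varphi^*M_j|=2|Q_j(n)|<mn_i^2/2\qquad\mbox{for every }j.
\end{equation}
By Lemma \ref{le:degrees}(2), the assumptions of Lemma \ref{le:R}(2) hold for $R(M_j,p_i^*H_j,p_i^*H_j')$. Hence $\varphi^*M_j$ is trivial, and $Q_j(n)=0$ for every $j$. This is the ``only if'' part of (1).

In the situation of (2) we must have $n_0\neq0$. Then the first component $\varphi_0:X\to X$ of $\varphi$ is non-constant, hence finite and surjective. The canonical class of $X$ is $\pi^*\Theta^2$. So the ramification divisor of $\varphi_0$, which is effective, has degree $2-2n_0^2$. Thus $n_0=\pm1$, and one of $\pm n$ is a zero of the required kind.

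Conversely, let $n$ be a zero as in (1) or (2). Define $\varphi:X\to W$ by
\[
\varphi=([n_0],\ldots,[n_r])\quad\mbox{in case (1)},\qquad\varphi=(\mathrm{id}_X,n_1\pi,\ldots,n_r\pi)\quad\mbox{in case (2)}.
\]
This morphism is non-constant, and every $\varphi^*M_j$ is trivial by Lemma \ref{le:degrees}(1). By Lemma \ref{le:R}(1), it lifts to each factor of $Y$, and hence to $Y$.
\end{proof}

\begin{theorem}\label{thm:morphism}
\begin{enumerate}
\item For every $g\geq3$ there is a smooth projective variety $X$ of general type and dimension $g$ such that the morphism problem with source $X$ is undecidable.
\item For every abelian variety $A$ of dimension at least two with $\operatorname{End}(A)=\Z$, the morphism problem with source $A$ is undecidable.
\end{enumerate}
\end{theorem}

\begin{proof}
The variety $Y$ of Proposition \ref{prop:morphism} can be computed from the forms $Q_j$. For (1), let $X$ be the double cover, and combine Proposition \ref{prop:morphism}(2) with Proposition \ref{prop:quadZ} and Theorem \ref{thm:htp}(1). For (2), combine Proposition \ref{prop:morphism}(1) with Proposition \ref{prop:quadQ}.
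\end{proof}

\begin{corollary}
No algorithm decides whether a smooth projective variety contains a simple abelian surface.
\end{corollary}

\begin{proof}
Take $g=2$ and $X=A$ in Proposition \ref{prop:morphism}. If the $Q_j$ have a common non-zero integer zero, they have one with coprime coordinates. Then $([n_0],\ldots,[n_r])$ is a closed immersion, and so is its lift $A\to Y$.

Conversely, let $A'\subseteq Y$ be a simple abelian surface. Every non-zero effective divisor on $A'$ is ample, so $A'$ has no non-constant morphism to a curve. By Lemma \ref{le:product}(3), there is a non-constant morphism $A'\to A$. Hence $A'$ is isogenous to $A$, and an isogeny $A\to A'$ gives a non-constant morphism $A\to Y$. Now apply Propositions \ref{prop:morphism}(1) and \ref{prop:quadQ}.
\end{proof}

A small change in the centers gives the result on smooth families.

\begin{theorem}\label{thm:smooth}
Let $A$ be an abelian variety of dimension at least two with $\operatorname{End}(A)=\Z$. No algorithm decides, given a smooth projective variety $Y$ and a smooth surjective morphism $Y\to A$, whether this morphism has a section.
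\end{theorem}

\begin{proof}
Take $X=A$, and let the forms $Q_j$ be obtained from a polynomial $F$ by Proposition \ref{prop:quadZ}. Put $q_i=2p_i-p_0$ for $1\leq i\leq r$. Let $Y$ be the fiber product over $W=A^{r+1}$ of the varieties
\[
R(M_j,q_i^*H_j,q_i^*H_j'),\qquad 1\leq i\leq r,\quad 1\leq j\leq s,
\]
and map it to $A$ through $p_0$. The morphism $(p_0,q_1,\ldots,q_r):W\to A^{r+1}$ is an isogeny, hence \'etale. So the divisors involved form a transversal family on $W$ and on every fiber of $p_0$. By Lemma \ref{le:product}, $Y$ is a smooth projective variety and $Y\to A$ is smooth and surjective.

If $(1,n_1,\ldots,n_r)$ is a common integer zero of the $Q_j$, then $(\mathrm{id}_A,[n_1],\ldots,[n_r])$ lifts to a section of $Y\to A$, by Lemmas \ref{le:degrees}(1) and \ref{le:R}(1).

Conversely, a section induces a morphism $\varphi:A\to W$ whose vector of indices $n$ has $n_0=1$. Choose $i\geq1$ with $|n_i|$ maximal among $|n_1|,\ldots,|n_r|$. The morphism $q_i\circ\varphi$ has index $2n_i-1$, and
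\[
|2n_i-1|\geq\max(1,|n_i|)=\max(|n_0|,\ldots,|n_r|).
\]
Thus (\ref{eq:bound}) holds with $2n_i-1$ in place of $n_i$ on the right. Lemmas \ref{le:degrees} and \ref{le:R}(2) then give $Q_j(n)=0$ for every $j$. So $Y\to A$ has a section if and only if $F$ has an integer zero, and Theorem \ref{thm:htp}(1) applies.
\end{proof}

\begin{remark}
In each of our problems the positive instances can be listed by searching through all morphisms. So each problem is Turing equivalent to the halting problem.
\end{remark}

\section{Appendix}

It remains to construct the double cover used in Notation and Assumptions \ref{not:A}.

\begin{lemma}\label{le:cover}
Let $A$ and $\Theta$ be as in Notation and Assumptions \ref{not:A}, with $g\geq3$. Let $\pi:X\to A$ be the double cover defined by the line bundle $\Theta^2$ and branched along a smooth divisor $\Sigma\in|\Theta^4|$. Then $X$ is a smooth projective variety with canonical bundle $\pi^*\Theta^2$, its Picard number is one, and every morphism $X\to A$ has the form $n\pi+a$ with $n\in\Z$ and $a\in A(k)$.
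\end{lemma}

\begin{proof}
Smoothness and the formula for the canonical bundle are standard. In particular $X$ is of general type. Over $\C$, splitting $\pi_*\Q$ under the covering involution gives
\[
H^i(X,\Q)=H^i(A,\Q)\oplus H^i_c(A\setminus\Sigma,{\mathbb L}),
\]
where ${\mathbb L}$ is a local system of rank one. The variety $A\setminus\Sigma$ is smooth and affine of dimension $g$. By the Andreotti--Frankel theorem and Poincar\'e duality, the second summand vanishes for $i<g$. So $\pi^*$ is an isomorphism of rational Hodge structures in degrees one and two.

In degree two this shows that $X$ has the same Picard number as $A$. In degree one it shows that the homomorphism $\operatorname{Alb}X\to A$ induced by $\pi$ is an isogeny. Up to translation $\pi$ factors through this isogeny, so its degree is one or two. If it were two, $X$ would be birational to an abelian variety, which is impossible. Hence $\pi$ is an Albanese morphism of $X$, and the last assertion follows from $\operatorname{End}(A)=\Z$.
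\end{proof}

\end{document}
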